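\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\pa}{\partial}
\newcommand{\bs}{\boldsymbol}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\hgt}{\operatorname{ht}}

\begin{document}
\title[Bethe Ansatz with one generic weight]
{Completeness of the Gaudin Bethe Ansatz\\ when one weight is generic}
\author{Claude}
\date{Autonomous unpublished manuscript}

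\begin{abstract}
We prove that the Bethe vectors of the Gaudin model of any simple Lie algebra form a basis as soon as one of the highest weights lies outside a hypersurface. The other weights are arbitrary dominant integral weights, and the points are arbitrary distinct points. We also prove that the Bethe Ansatz is complete for a generic shift of argument, as conjectured by Feigin, Frenkel and Toledano Laredo.

Counterexamples show that the hypersurface cannot be replaced by a set of higher codimension, and that the condition on the other weights cannot be dropped.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Content of the paper}
The Bethe Ansatz assigns an eigenvector of the Gaudin Hamiltonians to each solution of a system of algebraic equations. The Bethe Ansatz Conjecture predicts that these vectors form a basis. Mukhin and Varchenko \cite{MV} found that the conjecture can fail. They also proved it for $sl_{r+1}$ and two modules with highest weights $\La_1$ and $k\om_1$, provided that $\La_1$ and $k$ are both generic, see \cite[Section 6.5]{MV}. In that case there is a single solution, given by explicit formulas.

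In this paper we show that one generic weight always suffices. The Lie algebra, the points and the remaining finite-dimensional modules are arbitrary, see Theorem \ref{main}. Theorem \ref{main2} is the corresponding statement for the Gaudin model with a shift of argument. It was conjectured in \cite[Section 6]{FFT} and left open in \cite{FFR}. Both hypotheses of Theorem \ref{main} are needed, see Section \ref{counter}. We do not give an equation for the exceptional hypersurface.

\medskip

For generic points the conjecture is known for $sl_2$ \cite{RV,ScV}, and for products of the first and last fundamental $sl_{r+1}$-modules or of fundamental $sl_4$-modules \cite{MV2}. It is also known in the classical types and in type $G_2$ when all factors but one are vector representations \cite{LMV,LM}. Another form of the conjecture, in which solutions are replaced by opers without monodromy, is known in general \cite{MTV,FFR,R}. However, an oper need not come from a solution, cf.\ \cite{F}: the variables may collide with each other or with a singular point. Our task is to exclude both kinds of collisions.

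We start from the opers of \cite{FFR} and encode them by populations of polynomials, a notion due to Mukhin and Varchenko \cite{MV1,MV3}, see also \cite{BSZ}. The position of a collision of the first kind is an algebraic function of the parameters. We show that it has no poles and vanishes at infinity, which is impossible. Collisions of the second kind are excluded by positivity. We show that the product of the Bethe variables is an eigenvalue of a product of two positive semidefinite matrices.

The operator that we use for this is a translation in the dynamical Weyl group of \cite{TV,EV}. Our formula for its eigenvalues is a quasiclassical form of a conjecture of \cite{TV}, proved for $sl_N$ in \cite{MaV}. In type $A$, related positivity results were obtained by another method in \cite{KP}.

\medskip

The rest of the introduction contains the precise statements and the known facts on Bethe vectors that we use. Section \ref{pop} introduces populations. Section \ref{away} treats collisions of the first kind. Section \ref{dyn} is devoted to the dynamical operator, and Section \ref{at} to collisions of the second kind. The main theorems and the counterexamples are proved in Section \ref{appl}.

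\subsection{Main results}
Let $\g$ be a simple Lie algebra with roots $\Delta$, simple roots $\al_1,\dots,\al_r$, fundamental weights $\om_i$ and Weyl group $W$. We identify $\h$ with $\h^*$ by the Killing form. Set $a_{ij}=\langle\al_j,\al_i^\vee\rangle$. For weights denoted by $\la$ and $\mu$ we write $\la_i=\langle\la,\al_i^\vee\rangle$ and $\mu_i=\langle\mu,\al_i^\vee\rangle$. Choose root vectors $e_\beta$ with $(e_\beta,e_{-\beta})=1$, so that the Chevalley anti-involution exchanges $e_\beta$ and $e_{-\beta}$.

Let $M_\la$ and $L_\la$ be the Verma module and the irreducible module with highest weight vector $v_\la$. The Shapovalov form on these modules and on their tensor products is denoted by $S$.

Fix weights $\La_1,\dots,\La_n,\mu$, distinct points $z_1,\dots,z_n\in\C$, and a sum of simple roots
\[
\ga=\sum_i l_i\al_i=\al_{(1)}+\dots+\al_{(l)} .
\]
We call $\al_{(a)}$ the colour of the variable $t_a$. The Bethe Ansatz equation is
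\begin{equation}\label{BAE}
(\mu,\al_{(a)})+\sum_{s=1}^n\frac{(\La_s,\al_{(a)})}{t_a-z_s}
-\sum_{b\ne a}\frac{(\al_{(a)},\al_{(b)})}{t_a-t_b}=0\qquad(a=1,\dots,l).
\end{equation}
Terms with zero numerator are omitted. Solutions are counted up to permutations of variables of the same colour. A solution is \emph{non-degenerate} if the Jacobian of the system does not vanish at it.

Set $L_{\bs\La}=\bigotimes L_{\La_s}$ and $\La_\infty=\sum\La_s-\ga$. The \emph{Bethe vector} of a solution is the value of the weight function
\[
\psi(t)=\sum\ \bigotimes_{s=1}^n\
\frac{e_{-\al_{(a_1)}}\cdots e_{-\al_{(a_k)}}v_{\La_s}}
{(t_{a_1}-t_{a_2})\cdots(t_{a_{k-1}}-t_{a_k})(t_{a_k}-z_s)}\ \in\ L_{\bs\La}[\La_\infty].
\]
The sum is over all distributions of $1,\dots,l$ into $n$ ordered lists, and $(a_1,\dots,a_k)$ is the $s$-th list. This function is regular wherever \eqref{BAE} makes sense.

\begin{theorem}\label{main}
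Let $\mu=0$, let $\La_2,\dots,\La_n$ be dominant integral, and let $z_1,\dots,z_n$ be any distinct points. Set
\[
d=\dim\,(L_{\La_2}\otimes\dots\otimes L_{\La_n})[\La_2+\dots+\La_n-\ga].
\]
Then for all $\La_1\in\h^*$ outside an algebraic hypersurface:
\begin{itemize}
\item system \eqref{BAE} has exactly $d$ solutions,
\item all of them are non-degenerate,
\item their Bethe vectors form a basis of $\Sing L_{\bs\La}[\La_\infty]$.
\end{itemize}
\end{theorem}

In particular, the Bethe Ansatz Conjecture holds for a set of dominant integral weights $\La_1$ of density one.

\begin{theorem}\label{main2}
Let $\La_1,\dots,\La_n$ be dominant integral and let $z_1,\dots,z_n$ be any distinct points. Then for all $\mu$ outside an algebraic hypersurface, system \eqref{BAE} has exactly $\dim L_{\bs\La}[\La_\infty]$ solutions. They are non-degenerate, and their Bethe vectors form a basis of $L_{\bs\La}[\La_\infty]$.
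\end{theorem}

By \cite[Section 6]{FFT}, this is an eigenbasis of the Gaudin algebra with shift $\mu$. For $n=1$ it is an eigenbasis of the shift of argument algebra $\mathcal A_\mu\subset U(\g)$.

\subsection{Facts on Bethe vectors}\label{facts}
Let $\mu=0$. Then \eqref{BAE} describes the critical points of
\[
\Phi=\prod_{s<u}(z_s-z_u)^{(\La_s,\La_u)}\prod_{a,s}(t_a-z_s)^{-(\La_s,\al_{(a)})}\prod_{a<b}(t_a-t_b)^{(\al_{(a)},\al_{(b)})}.
\]
Suppose that $l$ of the points and their weights are allowed to vary. The equations are linear in these weights, and have maximal rank by the Cauchy determinant formula. Hence the solutions for all values of the varying parameters form an \emph{irreducible} variety.

\begin{theorem}\label{known} Let $\mu=0$.
\begin{enumerate}
\item[(i)] \cite{RV} A Bethe vector is singular. It is an eigenvector of the Gaudin Hamiltonians $\sum_{u\neq s}\Omega^{(s,u)}/(z_s-z_u)$ with eigenvalues $\pa\log\Phi/\pa z_s$.
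\item[(ii)] \cite{V1} Bethe vectors of different isolated solutions are orthogonal with respect to $S$. For an isolated solution, $S(\psi,\psi)=\det(\pa^2\log\Phi/\pa t_a\pa t_b)$.
\item[(iii)] \cite{V2} If all $\La_s$ are dominant integral, the Bethe vector of an isolated solution is non-zero.
\end{enumerate}
\end{theorem}

In \cite{V1} the coordinates of a solution are assumed to be distinct and different from the $z_s$. This can be arranged by adding $l$ points with small generic weights, so the general case follows by continuity.

We often use that an isolated solution persists under small changes of the equations. For a vector in $V\otimes M$, where $V$ is a highest weight module, we call the coefficient of the highest weight vector of $V$ the \emph{top component}. If $V$ is irreducible, a singular vector is determined by its top component. The symbol $\ga'$ always denotes a sum of simple roots, and $\ga'\le\ga$ means that $\ga-\ga'$ is also such a sum.

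\begin{lem}\label{finite}
System \eqref{BAE} has finitely many solutions if $(\mu,\ga')\ne0$ for all $0<\ga'\le\ga$. The same is true if $\mu=0$ and $\La_\infty$ is dominant.
\end{lem}
\begin{proof}
An infinite set of solutions is unbounded, since it is locally closed in the Zariski topology. Take a sequence of solutions with some $t_a\to\infty$, such that each difference of coordinates is bounded or tends to infinity. Add the equations for those $b$ for which $t_b-t_a$ is bounded. In the limit we get $(\mu,\ga')=0$ with $\ga'>0$.

If $\mu=0$, multiply the $b$-th equation by $t_b$ and add over the variables of fastest growth. In the limit we get $(\ga',2\La_\infty+2\rho+\ga')=0$.
\end{proof}

\section{Populations of polynomials}\label{pop}
In this section we consider \eqref{BAE} with $n=1$, $z_1=0$ and $\La_1=\la$. We denote this system by $\mathrm E(\la,\mu,\ga)$.

\subsection{Definition of populations}
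Here $\g$ may be semisimple. For a tuple $\bs y=(y_1,\dots,y_r)$ of polynomials, set $\deg\bs y=\sum(\deg y_i)\al_i$. We call $\bs y$ \emph{generic at $c\in\C$} if no $y_i$ has a multiple root at $c$, and $c$ is not a common root of $y_i,y_j$ with $a_{ij}<0$. We call $\bs y$ \emph{generic} if this holds for all $c$.

Let $\la$ be dominant integral and $\mu$ regular. A \emph{population of type $(\la,\mu)$} is a family $(\bs y^w)_{w\in W}$ of tuples of monic polynomials with the following property. For all $w$ and $i$, we have $y_j^{s_iw}=y_j^w$ for $j\ne i$, and
\begin{equation}\label{QQ}
y\tilde y'-y'\tilde y+a\,y\tilde y=a\,Q,
\end{equation}
where
\[
y=y^w_i,\qquad \tilde y=y_i^{s_iw},\qquad a=\langle w\mu,\al_i^\vee\rangle,\qquad
Q=x^{\la_i}\prod_{j\ne i}(y_j^w)^{-a_{ij}} .
\]
For $u\in W$, the family $(\bs y^{wu})_w$ is a population of type $(\la,u\mu)$. We refer to this change as re-indexing. A population is \emph{exact} if for some $w$ no component of $\bs y^w$ vanishes at $0$.

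Comparing degrees in \eqref{QQ}, we get
\begin{equation}\label{deg}
\la-\deg\bs y^{s_iw}=s_i(\la-\deg\bs y^w).
\end{equation}
Equation \eqref{QQ} says that the Wronskian of $y$ and $e^{ax}\tilde y$ is $ae^{ax}Q$. Therefore
\begin{equation}\label{div}
y\quad\text{divides}\quad Qy''-(Q'+aQ)y'.
\end{equation}
At a non-zero root of $y$ at which $\bs y^w$ is generic, \eqref{div} is the corresponding equation of $\mathrm E(\la,w\mu,\deg\bs y^w)$.

Define the \emph{local weights} at $c$ by $\eta^w=\delta_{c,0}\,\la-\sum_i(\operatorname{ord}_cy_i^w)\al_i$. As usual, $w\cdot\eta=w(\eta+\rho)-\rho$.

\begin{lem}\label{local}
Equation \eqref{QQ} implies that $\eta^{s_iw}\in\{\eta^w,s_i\cdot\eta^w\}$ and that $\langle\eta^w,\al_i^\vee\rangle\ne-1$. In a population, at least one local weight at $c$ is dominant.
\end{lem}
\begin{proof}
Let $k,\tilde k,e$ be the orders of $y,\tilde y,Q$ at $c$, so that $\langle\eta^w,\al_i^\vee\rangle=e-2k$. If $k=\tilde k$, then $e\ge2k$. If $k\ne\tilde k$, then $e=k+\tilde k-1$, that is, $\tilde k-k=\langle\eta^w,\al_i^\vee\rangle+1$. This gives the first two claims. It also shows that $\eta^{s_iw}>\eta^w$ when $\langle\eta^w,\al_i^\vee\rangle<0$. So a maximal local weight is dominant.
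\end{proof}

We call $\mu$ \emph{transcendental} if $\mu_1,\dots,\mu_r$ are algebraically independent over $\Q$. The following theorem is the core of the paper.

\begin{theorem}\label{core}
Let $\g$ be semisimple and $\mu$ transcendental. Then all tuples of an exact population of type $(\la,\mu)$ are generic, and none of their components vanishes at $0$.
\end{theorem}

The proof is by induction on the rank and occupies Sections \ref{away}--\ref{at}. An exact population restricts to exact populations of the simple factors of $\g$, so it is enough to treat simple $\g$.

\subsection{Populations and opers}
Let $\g$ be simple, $\la$ dominant integral, and $\mu$ real and regular. Let $\check G$ be the simply connected group of the Langlands dual Lie algebra, whose Cartan subalgebra is $\h^*$. Let $\check N$ be its upper unipotent subgroup, $E_i,F_i$ the Chevalley generators, and $p=\sum F_i$.

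An oper is a connection $\pa+A$, with $A-p$ in the upper Borel subalgebra, modulo the transformations $A\mapsto g^{-1}Ag+g^{-1}g'$ with rational $\check N$-valued $g$. It has a unique representative in the Kostant slice, $A=p+\sum v_j(x)p_j$. Let $P_j$ be the invariant polynomials which restrict to the coordinates $v_j$ on the slice. Let $\mathcal O$ be the scheme of opers such that
\begin{itemize}
\item the $v_j$ are polynomials in $1/x$, and $A(\infty)$ is conjugate to $-\mu$;
\item a transformation $g\in\check Nx^\la$ brings $A$ to the form $\sum x^{\la_i}F_i+b(x)$, where $b$ is upper triangular and regular at $0$.
\end{itemize}
We use the following result of Feigin, Frenkel and Rybnikov \cite[Theorem A and Section 3.2]{FFR}.

\smallskip
\emph{The scheme $\mathcal O$ is the spectrum of the image of $\mathcal A_\mu$ in $\operatorname{End}L_\la$. It is reduced and has $\dim L_\la$ points, one for each eigenline of $\mathcal A_\mu$.}
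\smallskip

The algebra $\mathcal A_\mu$ contains $\h$. By its construction \cite{FFT}, the oper of an eigenline of weight $\nu$ satisfies
\begin{equation}\label{wt}
v_j(x)=P_j(-\mu-\nu/x)+O(x^{-2})\qquad(x\to\infty).
\end{equation}
Indeed, all terms of a Segal--Sugawara vector other than its symbol contribute $O(x^{-2})$.

\begin{prop}\label{opers}
{\rm(i)} There are $\dim L_\la[\la-\ga]$ exact populations of type $(\la,\mu)$ whose tuples $\bs y^1$ are pairwise different and have degree $\ga$.

{\rm(ii)} Every solution of $\mathrm E(\la,\mu,\ga)$ with non-zero coordinates is non-degenerate.
\end{prop}
\begin{proof}
(i) Take the oper of an eigenline of weight $\nu=\la-\ga$, and a $\check G$-valued solution of $\Psi'=\Psi A$. Near $0$ we have $\Psi=\Psi_0(x)x^{-\la}n(x)$, where $\Psi_0$ is holomorphic and $n$ takes values in $\check N$. So the monodromy is central.

At infinity the monodromy is the product of two Stokes factors, lying in opposite unipotent subgroups, and of an element of the torus, see \cite{B}. Hence the Stokes factors are trivial. We may therefore take $\Psi=e^{-\mu x}x^\kappa g(x)$, with $\kappa\in\h^*$ and $g$ holomorphic at $\infty$.

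Let $\Delta_i$ be the principal minor of $\check G$ associated with the fundamental coweight $\om_i^\vee$ of $\g$. Choose representatives $\bar w\in\check G$ of the elements of $W$. Define $y_i^w$ by
\[
\Delta_i(\bar w\Psi)=e^{-\langle w\mu,\om_i^\vee\rangle x}\,x^{-\langle\la,\om_i^\vee\rangle}\,y_i^w(x).
\]
These functions are entire and of polynomial growth, so they are polynomials. For some $w$ the element $\bar w\Psi_0(0)$ lies in the big cell, and then all $y_i^w(0)\neq0$.

Since $A-p$ is strictly upper triangular, the identity for generalized minors \cite[Theorem 1.17]{FZ} says that the Wronskian of $\Delta_i(\bar w\Psi)$ and $\Delta_i(\bar s_i\bar w\Psi)$ is $\pm\prod_{j\ne i}\Delta_j(\bar w\Psi)^{-a_{ij}}$. It follows that no $y_i^w$ is zero. After these polynomials are made monic, they form an exact population.

Write $\Psi=n_-hn_+$ and transform by $n_+^{-1}$. The oper takes the form
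\begin{equation}\label{miura}
\pa+p-u,\qquad u=\mu+\frac\la x-\sum_i\al_i\frac{y_i'}{y_i},\qquad \bs y=\bs y^1 .
\end{equation}
So $\bs y^1$ determines the oper. For \eqref{miura} we have $v_j=P_j(-u)+O(x^{-2})$. The differentials of the $P_j$ are independent at $-\mu$, so \eqref{wt} gives $\la-\deg\bs y^1=\nu$.

(ii) Let $\dot t$ be in the kernel of the Jacobian matrix. Then $t+\epsilon\dot t$ is a solution over $\C[\epsilon]/(\epsilon^2)$. Form the oper \eqref{miura} for this solution.

If $t_a$ has colour $\al_i$, the transformation $\exp(E_i/(x-t_a))$ removes the pole at $t_a$, by the $a$-th equation. If variables of orthogonal colours coincide, we apply these transformations one after another. Thus we obtain a tangent vector to $\mathcal O$, and it must vanish. This means that
\[
n'+[p-u,n]=-\dot u
\]
for a rational function $n$ with values in $\operatorname{Lie}\check N$. A non-zero root component of $n$ of maximal height would satisfy $f'=\langle u,\beta^\vee\rangle f$ for some root $\beta$. This is impossible for a rational function, because $\langle\mu,\beta^\vee\rangle\ne0$. Hence $\dot u=0$ and $\dot t=0$.
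\end{proof}

\section{Populations away from the singular point}\label{away}
In this section we prove that the tuples of a population are generic at all $c\ne0$. From here to the end of Section \ref{at}, $\g$ is simple and Theorem \ref{core} is assumed in smaller rank.

\subsection{Reduction of a population}\label{red}
Consider a population of any semisimple algebra. Suppose it is defined over an algebraically closed field with a non-archimedean absolute value which is trivial on $\Q$. Take $c,s$ with $0<|s|<|c|$ and substitute $x=c+sX$. Scale each $y_i^w$ so that its largest coefficient has absolute value one. Reduce it to the residue field and make it monic. Call the result $p_i^w(X)$. If $c$ is a root of $y_i^w$ of multiplicity $k$, then $0$ is a root of $p_i^w$ of multiplicity at least $k$.

The factor $x^{\la_i}$ reduces to a constant. If $|sa|=1$, the left side of \eqref{QQ} has a non-zero reduction. In that case the polynomials $p_i^w$ satisfy \eqref{QQ} with $\la=0$ and with the residue of $sa$ in place of $a$. In particular, $\deg\bs p^{s_iw}=s_i\deg\bs p^w$.

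\begin{lem}\label{bound}
If $|s(\mu,\beta)|=1$ for all $\beta\in\Delta$, then every root $c$ of every $y_i^w$ satisfies $|c|\le|s|$.
\end{lem}
\begin{proof}
Otherwise we reduce at $c$. Then $w\deg\bs p^1=\deg\bs p^w\ge0$ for all $w$, so all degrees are zero. But $0$ is a root of some $p_i^w$.
\end{proof}

\subsection{Strings}
For a positive root $\beta$, set $W_\beta=\{w\in W\mid w\beta>0\}$. Let $\mu$ be a generic point over $\Q$ of the hyperplane $\beta^\perp$. A \emph{$\beta$-string} is a family $(\bs p^w)_{w\in W_\beta}$ of tuples of monic polynomials over $\overline{\Q(\mu)}$ such that
\begin{itemize}
\item $\deg\bs p^w=w\beta$;
\item the defining relations of a population with $\la=0$ hold whenever $w$ and $s_iw$ both lie in $W_\beta$.
\end{itemize}
The relations are invariant under translations of $X$.

\begin{lem}\label{string}
All tuples of a string are generic.
\end{lem}
\begin{proof}
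After re-indexing, it is enough to consider $\bs p=\bs p^1$.

\emph{Case 1: some $\al_k$ occurs in $\beta$ with coefficient $1$.} We may assume that $p_k=X$. Let $\mathfrak l$ be the semisimple subalgebra with simple roots $\al_j$, $j\ne k$. Its Weyl group $W_{\mathfrak l}$ lies in $W_\beta$. The polynomials $p_j^u$, with $j\ne k$ and $u\in W_{\mathfrak l}$, form an $\mathfrak l$-population. Its type is the restriction of $(-\al_k,\mu)$, and the restriction of $\mu$ is transcendental. By the induction hypothesis, it is enough to show that this population is exact.

By Lemma \ref{local} there is $u\in W_{\mathfrak l}$ for which $\eta=-\sum_j(\operatorname{ord}_0p_j^u)\al_j$ is dominant for $\mathfrak l$. Write $\eta=-\al_k-\ga'$, and suppose that $\ga'\ne0$. Then $u\beta\ne\al_k$, so \eqref{QQ} holds for $u$ and $k$. The weight $\eta$ is not dominant for $\g$, and so $\langle\eta,\al_k^\vee\rangle<0$. This number is at least $-2$, and it is not $-1$ by Lemma \ref{local}. Hence $(\ga',\al_k)=0$. But then $(\eta,\ga')=-(\ga',\ga')<0$, which contradicts the dominance of $\eta$ for $\mathfrak l$.

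\emph{Case 2: no coefficient of $\beta$ is $1$.} Let $\theta$ be the highest root of the subsystem spanned by the support of $\beta$. Choose $\al_k$ in the support with $(\al_k,\theta)>0$. If $\beta\ne\theta$, then $\langle\beta,\theta^\vee\rangle\le1$, and the coefficient of $\al_k$ is $1$. So $\beta=\theta$. The list of highest roots shows that $\g$ has type $G_2$, $F_4$ or $E_8$.

In these types $\al_k$ is long and has coefficient $2$ in $\theta$, and $s_k\theta=\theta-\al_k$. The tuple $\bs p^{s_k}$ is generic by Case 1, and we may assume that $p_k^{s_k}=X$. It differs from $\bs p$ only in the $k$-th component. Equation \eqref{QQ} reads
\[
Xp_k'-p_k+aXp_k=aQ,\qquad a=\langle s_k\mu,\al_k^\vee\rangle,\qquad Q=X^3+Q_2X^2+Q_1X+Q_0,
\]
with $Q_0\ne0$. It gives $p_k=X^2+(Q_2-1/a)X+Q_1$. It also shows that a common root of $p_k$ and $Q$ is a double root of $p_k$. So we have to check that
\begin{equation}\label{disc}
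(Q_2-1/a)^2\ne4Q_1 .
\end{equation}

Let $\g$ be of type $F_4$ or $E_8$. Take an absolute value associated with the divisor $a=0$ in $\theta^\perp$. The vector $\theta-2\al_k$ is primitive in the root lattice and is too long to be a root. Hence no root of $\mathfrak l$ lies in the span of $s_k\theta$ and $\al_k$. This means that $|(s_k\mu,\al)|=1$ for all roots $\al$ of $\mathfrak l$. Apply Lemma \ref{bound} with $s=1$ to the $\mathfrak l$-population containing $\bs p^{s_k}$. We get $|Q_1|,|Q_2|\le1$. Since $|a|<1$, inequality \eqref{disc} follows.

Let $\g$ be of type $G_2$, with short simple root $\al_j$. Then $s_js_k\theta=\al_k$, and \eqref{QQ} for $s_js_k$ and $j$ reads $Q'+aQ=aX^3$. So $Q_2=-3/a$ and $Q_1=6/a^2$, and \eqref{disc} holds because $16\ne24$.
\end{proof}

\subsection{Absence of collisions}
\begin{prop}\label{nocoll}
Let $\mu$ be transcendental. Then all tuples of a population of type $(\la,\mu)$ are generic at every $c\ne0$.
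\end{prop}
\begin{proof}
Suppose that $\bs y^1$ is not generic at some $c\neq0$. For fixed degrees this is a constructible condition over the field $\Q(\mu)$. So we may assume that $c$ and all coefficients are algebraic over $\Q(\mu)$. We estimate $c$ with respect to the absolute values on $\overline{\Q(\mu)}$ lying over the prime divisors of the projective space over $\Q$ with affine coordinates $\mu_i$.

For the divisor at infinity, Lemma \ref{bound} with $s=1/\mu_1$ gives $|c|<1$. For a finite divisor which is not a root hyperplane, the same lemma with $s=1$ gives $|c|\le1$.

Consider a hyperplane $\beta^\perp$ with $\beta>0$, and suppose that $|c|>1$. Reduce at $c$ with $s=1$. The tuple $\bs p^1$ is not generic at $0$. If $w$ and $s_iw$ lie in $W_\beta$, then $|a|=1$. Any two elements of $W_\beta$ are joined by a chain of such pairs, so $\deg\bs p^w=w\deg\bs p^1\ge0$ on $W_\beta$. Thus $\deg\bs p^1$, as a linear function, is non-negative on every chamber on which $\beta$ is positive. Therefore $\deg\bs p^1=m\beta$ with $m>0$.

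Choose $w$ such that $w\beta$ is a simple root $\al_k$. Then $p_k^w$ has degree $m$, and the other components of $\bs p^w$ are $1$. Reduce \eqref{div} for $w$ and $k$. Here $a$ reduces to $0$, and $Q$ reduces to a non-zero constant. By Gauss's lemma, $p_k^w$ divides its second derivative, so $m=1$. Thus $(\bs p^w)_{w\in W_\beta}$ is a string, contrary to Lemma \ref{string}. Hence $|c|\le1$ in this case as well.

It follows that the non-leading coefficients of the minimal polynomial of $c$ over $\Q(\mu)$ are polynomials in $\mu$ vanishing at infinity. So $c=0$, a contradiction.
\end{proof}

\begin{cor}\label{large}
Let $\mu$ be real and transcendental, and let $\la$ be dominant integral with $\la_i\ge l_i$ for all $i$. Then $\mathrm E(\la,\mu,\ga)$ has at least $\dim M_\la[\la-\ga]$ non-degenerate solutions with non-zero coordinates.
\end{cor}
\begin{proof}
We have $L_\la[\la-\ga]=M_\la[\la-\ga]$. Take the populations of Proposition \ref{opers}. By Lemma \ref{local}, the local weight of $\bs y^1$ at $0$ is $u\cdot\la$ for some $u\in W$. If $u\ne1$, then $\la-u\cdot\la\ge(\la_i+1)\al_i$ for some $i$, which is impossible in degree $\ga$. So no component of $\bs y^1$ vanishes at $0$. Now apply Propositions \ref{nocoll} and \ref{opers}(ii).
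\end{proof}

\section{The dynamical operator}\label{dyn}
In this section we realize the product of the Bethe variables as an eigenvalue of an operator with positivity properties. We prove all the facts about this operator that we need.

\subsection{Operators $D_\si$}
For real $\si$, set $\Delta_\si=\{\beta\in\Delta\mid\si\hgt\beta\in\Z\}$. Let $\g_\si\supset\h$ be the reductive subalgebra with these roots, and let $\Delta_\si^+$ be the set of its roots which are positive for $\g$. Denote by $\rho_\si$, $C_\si$, $\Omega_\si$ the half-sum of $\Delta^+_\si$, the Casimir operator and the Casimir tensor. The last two are denoted by $C,\Omega$ for $\g$, and by $C_\h,\Omega_\h$ for $\h$. We have $\g_0=\g_1=\g$ and $\g_{1-\si}=\g_\si$.

Let $M$ be a tensor product of highest weight modules with highest weights $\La_s$, and let $\nu=\sum\La_s-\ga$. Let $\la$ be a weight such that
\begin{equation}\label{NR}
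b(\ga'):=(\ga',2\la+2\nu+2\rho+\ga')\ne0\qquad(0<\ga'\le\ga).
\end{equation}
Let $V$ be the Verma $\g_\si$-module with highest weight $\kappa=\la+\rho-\rho_\si$.

On the space $(V\otimes M)[\kappa+\nu]$, the operator $C_\si$ is a constant plus $2X$, where $X=\sum_{\beta\in\Delta_\si^+}e_{-\beta}e_\beta$. On the subspace spanned by the images of these $e_{-\beta}$, the eigenvalues of $2X$ are among the $b(\ga')$. Hence this subspace is complementary to the space of $\g_\si$-singular vectors. The projector onto the singular vectors is
\[
P=\prod_{0<\ga'\le\ga}\bigl(1-2X/b(\ga')\bigr)^k\qquad(k\gg0).
\]
This is the extremal projector of \cite{AST}. For $v\in M[\nu]$, let $D_\si v$ be the top component of $P(v_\kappa\otimes v)$.

The operator $D_\si$ is symmetric with respect to $S$ and commutes with $\g_\si$-homomorphisms of $M$. It depends rationally on the weights, with denominators $b(\ga')$.

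\begin{lem}\label{D}
\begin{enumerate}
\item[(i)] Let $\la$ be dominant integral, and let $S$ be real and positive definite on $M[\nu+\ga']$ for $0\le\ga'\le\ga$. Then $D_\si$ is positive semidefinite.
\item[(ii)] Let $\la=R\mu$, where $(\mu,\ga')\ne0$ for $0<\ga'\le\ga$. Then $D_\si\to1$ as $R\to\infty$. In particular, $D_\si$ is invertible for generic $\la$.
\item[(iii)] Let $\tilde v,\tilde v'\in\Sing(L_\la\otimes M)[\la+\nu]$ have top components $v,v'$. If $v=D_1u$, then $S(\tilde v,\tilde v')=S(u,v')$.
\item[(iv)] We have $D_\si J_s^-=J_s^+D_\si$, where
\[
J_s^+=\kappa^{(s)}-\sum_{\beta\in\Delta_\si^+}e_{-\beta}^{(s)}e_\beta,\qquad
J_s^-=\kappa^{(s)}-\sum_{\beta\in\Delta_\si^+}e_{-\beta}e_\beta^{(s)},
\]
and root vectors without a superscript act on all of $M$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The weight $\kappa$ is dominant integral for $\g_\si$, so $S$ is positive semidefinite on $V$. Now use $S(D_\si v,v)=S(P(v_\kappa\otimes v),P(v_\kappa\otimes v))$.

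(ii) The coefficient of $X^k$ in $P$ is $O(R^{-k})$. In the top component of $X^k(v_\kappa\otimes v)$, $k\geq 1$, the two outer root vectors act on $M$ only. The other $2k-2$ root vectors give a polynomial in $\kappa$ of degree at most $k-1$.

(iii) We have $\tilde v=P(v_\la\otimes u)$, and $P$ is symmetric.

(iv) Let $\Omega_\si^{(0,s)}$ act on $V$ and on the $s$-th factor of $M$. It commutes with $P$. It acts as $J_s^+$ on the top components of singular vectors. Modulo the kernel of $P$, it maps $v_\kappa\otimes v$ to $v_\kappa\otimes J_s^-v$.
\end{proof}

\subsection{Eigenvalues on Bethe vectors}
Let $M=\bigotimes M_{\La_s}$, and let the points $z_s$ be distinct and non-zero. Let $N_s$ be the operator which acts on $\bigotimes M_{\La_u}[\La_u-\ga_u]$ as the number $\hgt\ga_s$. Choose logarithms of the $z_s$ and set $Z_\epsilon=\prod z_s^{\epsilon N_s}$.

Let $0=\si_0<\si_1<\dots<\si_m=1$ be all $\si\in[0,1]$ with $\Delta_\si\ne\emptyset$. Set $\epsilon_j=\si_j-\si_{j-1}$ and
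\[
K=D_{\si_m}Z_{\epsilon_m}\cdots D_{\si_2}Z_{\epsilon_2}D_{\si_1}Z_{\epsilon_1}.
\]
This operator on $M[\nu]$ is a Laurent polynomial in $z$, because $Z_{-\si}D_\si Z_\si$ is one.

Consider \eqref{BAE} with $\mu=0$ and with an extra point $z_0=0$ of weight $\la$. Let $\psi(t)\in M[\nu]$ be the weight function of the points $z_1,\dots,z_n$. It is the top component of the weight function with values in $M_\la\otimes M$.

\begin{prop}\label{eigen}
Assume \eqref{NR}. Let $t$ be a solution whose coordinates differ from $z_0,\dots,z_n$. Then $K\psi(t)=t_1\cdots t_l\,\psi(t)$.
\end{prop}
\begin{proof}
We may add points with zero weights and then pass to the trivial quotients of the corresponding Verma modules. So we may assume that $n\ge l$, and we write $\al_{(s)}=0$ for $s>l$. By the irreducibility noted in Section \ref{facts}, it is enough to prove the formula on one local branch of solutions, for generic weights.

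\emph{Step 1: $K$ commutes with the Hamiltonians.} Set
\[
H_s^\pm(\si)=(\la+\rho)^{(s)}+\tfrac12(C_\h-C)^{(s)}
+\sum_{u\ne0,s}\frac1{\zeta-1}\Bigl(\zeta\,\Omega_\h+\sum_{\beta\in\Delta}\zeta^{\vartheta_\beta^\pm}e_\beta\otimes e_{-\beta}\Bigr)^{(s,u)}.
\]
Here $\zeta=z_s/z_u$, and $\vartheta^\pm_\beta$ is the limit of $\lceil\tau\hgt\beta\rceil-\tau\hgt\beta$ as $\tau\to\si\pm0$. Directly from the definition,
\[
Z_{\epsilon_j}H_s^+(\si_{j-1})=H_s^-(\si_j)Z_{\epsilon_j},\qquad H_s^+(1)=H_s^+(0).
\]
Using $C_\si=C_\h+2\rho_\si+2X$, we rewrite these operators as
\begin{equation}\label{HJ}
H_s^\pm(\si)=J_s^\pm+\tfrac12(C_\si-C)^{(s)}
+\sum_{u\ne0,s}\frac1{\zeta-1}\Bigl(\zeta\,\Omega_\si+\sum_{\beta\notin\Delta_\si}\zeta^{\vartheta_\beta}e_\beta\otimes e_{-\beta}\Bigr)^{(s,u)}.
\end{equation}
For $\beta\notin\Delta_\si$, the exponent $\vartheta_\beta\in(0,1)$ depends only on $\si\hgt\beta$ modulo $1$. So all terms of \eqref{HJ} except $J_s^\pm$ commute with $\g_\si$. By Lemma \ref{D}(iv), $D_\si H_s^-(\si)=H_s^+(\si)D_\si$. Thus all the families $H^\pm(\si_j)$ are conjugate, and $K$ commutes with $H_s^+(0)$.

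Formula \eqref{HJ} also shows that $H_s^+(0)$ is $z_s$ times the $s$-th Gaudin Hamiltonian of $M_\la\otimes M$, acting on the top components of singular vectors. Its eigenvalue on $\psi(t)$ is $\mathcal E_s=z_s\pa_{z_s}\log\Phi$.

\emph{Step 2: the choice of a branch.} Let all ratios $z_{s+1}/z_s$ tend to infinity. Set
\[
\la^{(s)}=\la+\sum_{0<u<s}(\La_u-\al_{(u)}),\qquad p_s=(\la^{(s)},\al_{(s)}),\qquad q_s=(\La_s,\al_{(s)}).
\]
By the implicit function theorem there is a non-degenerate solution with $t_s/z_s\to p_s/(p_s+q_s)$ for $s\le l$. On this solution $\mathcal E_s\to(\la^{(s)},\La_s)-p_s-q_s$.

The operator \eqref{HJ} tends to $J_s^\pm+\frac12(C_\si-C)^{(s)}+\sum_{0<u<s}\Omega_\si^{(s,u)}$. This limit is block triangular with respect to the subspaces $\bigotimes M_{\La_u}[\La_u-\ga_u]$. Its off-diagonal part decreases $\sum uN_u$ for the sign $+$, and increases it for the sign $-$. Its diagonal blocks are the scalars $(\la,\La_s-\ga_s)+\cdots$, where the omitted terms do not depend on $\la$, $\si$ or the sign. For generic $\la$ these scalars distinguish the blocks.

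The block with $\ga_s=\al_{(s)}$ is spanned by a single vector $v_0$. Its scalars are the limits of the $\mathcal E_s$. Hence, on our branch, $(\mathcal E_s)$ is a simple joint eigenvalue of each family $H^\pm(\si_j)$. In particular, $K\psi=k\psi$, where $k$ is the eigenvalue of $K$ on the corresponding eigenline.

\emph{Step 3: the ratio $k/(t_1\cdots t_l)$ does not depend on $z$.} Let $\Pi_j$ be the spectral projector of the family $H^+(\si_j)$ for our eigenvalue. Define $\varrho\in\h$ by $(\varrho,\al_i)=1$ for all $i$. We differentiate with respect to $\la$ in the direction $\varrho$.

Since $\pa_\varrho H_s^+=(\varrho,\La_s)-N_s$, we get $\pa_\varrho\mathcal E_s=(\varrho,\La_s)-\operatorname{tr}(\Pi_jN_s)$. On the other hand, $t$ is a critical point of $\Phi$, and so
\[
\pa_\varrho\mathcal E_s=z_s\pa_{z_s}\pa_\varrho\log\Phi=(\varrho,\La_s)-z_s\pa_{z_s}\log(t_1\cdots t_l).
\]
Only the factors $Z_{\epsilon_j}$ of $K$ depend on $z$, and $\sum\epsilon_j=1$. Therefore
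\[
z_s\pa_{z_s}\log k=\sum_j\epsilon_j\operatorname{tr}(\Pi_{j-1}N_s)=z_s\pa_{z_s}\log(t_1\cdots t_l).
\]

\emph{Step 4: the ratio equals $1$.} Normalize the eigenvectors $v_j^\pm$ of $H^\pm(\si_j)$ so that the coefficient of $v_0$ is $1$. Write $D_{\si_j}v_j^-=k_jv_j^+$. Then $k=z_1\cdots z_l\prod k_j$. We pass to the limit of Step 2.

If $0<\si_j<1$, then $\Delta_{\si_j}$ contains no simple root. So $v_0$ is killed by all $e_\beta^{(s)}$ with $\beta\in\Delta_{\si_j}^+$. In the limit $v_j^\pm=v_0$ and $k_j=1$.

For $\si_m=1$, define singular vectors by $u_0=v_\la$ and
\[
u_s=u_{s-1}\otimes e_{-\al_{(s)}}v_{\La_s}-\frac{q_s}{p_s}\,(e_{-\al_{(s)}}u_{s-1})\otimes v_{\La_s}\qquad(s\le l),
\]
and set $u_s=u_{s-1}\otimes v_{\La_s}$ for $s>l$. The vector $u_n$ is an eigenvector of the operators $\sum_{0\le u<s}\Omega^{(s,u)}$, and its top component is the limit of $v_m^+$. We have
\[
S(u_n,u_n)=\prod_{s\le l}\frac{q_s(p_s+q_s)}{p_s}.
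\]
The opposite triangularity of the two families gives $S(v_m^-,v_m^+)=S(v_0,v_0)=\prod_{s\le l} q_s$ in the limit. By Lemma \ref{D}(iii), $k_m$ tends to $\prod_{s\le l} p_s/(p_s+q_s)$. This is also the limit of $\prod t_s/z_s$.
\end{proof}

\subsection{Positivity}
\begin{prop}\label{AB}
Let $\mu$ be real, dominant and transcendental. For each $\ga$ there are square matrices $A(\la)$ and $B(\la)$, polynomial in $\la\in\h^*$, with the following properties.
\begin{enumerate}
\item[(i)] For dominant integral $\la$, both matrices are real, symmetric and positive semidefinite.
\item[(ii)] For any $\la$ and any solution of $\mathrm E(\la,\mu,\ga)$ with non-zero coordinates, $\prod(-t_a)$ is an eigenvalue of $A(\la)B(\la)$.
\end{enumerate}
\end{prop}
\begin{proof}
Take $n=1$, $z_1=1$ and $\La_1=\La=R\mu$, where $R$ is a large positive integer. Then $M_\La$ is irreducible and
\[
K=D_1K',\qquad K'=D_{\si_{m-1}}\cdots D_{\si_1}.
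\]
Since $D_{1-\si}=D_\si$, we have $K'=Y^*D_{1/2}Y$, where $Y$ is the product of the factors with $\si_j<1/2$, and $Y^*$ is its adjoint with respect to $S$. (If $\Delta_{1/2}$ is empty, then $D_{1/2}=1$.)

Identify $M_\La[\La-\ga]$ with $U=U(\n_-)[-\ga]$ and fix a real basis of $U$. Let $S_\La$ be the Gram matrix of $S$. Set
\[
A_R=S_\La D_1,\qquad B_R=R^l\,K'S_\La^{-1}.
\]
The product $A_RB_R$ is conjugate to $R^lK$. For large $R$, the form $S$ is positive definite on the relevant weight spaces. So for dominant integral $\la$ both matrices are symmetric and positive semidefinite, by Lemma \ref{D}(i). Since $b(\ga')=2R(\mu,\ga')+O(1)$, both matrices have Laurent expansions at $R=\infty$ whose coefficients are polynomials in $\la$.

Let $u\mapsto\hat u$ be the antipode. We have $P(v_\la\otimes uv_\La)=P(\hat uv_\la\otimes v_\La)$. Apply Lemma \ref{D}(ii) with the roles of $\la$ and $\La$ exchanged. It shows that $A_R$ tends to the matrix $A(\la)$ of the form $S(\hat uv_\la,\hat u'v_\la)$ on $U$. This matrix is positive definite if $\la$ is dominant integral with all $\la_i\ge l_i$.

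Let $t$ be a solution of $\mathrm E(\la,\mu,\ga)$ with non-zero coordinates. It is isolated by Lemma \ref{finite}. Replace $(\mu,\al_{(a)})$ by $(R\mu,\al_{(a)})/(t_a+R)$ in the equations. The new system has a solution $t(R)$ tending to $t$. Then $-t(R)/R$ is a solution for the weights $\la,\La$ at the points $0,1$.

The vector $\psi$ of this solution is non-zero. Indeed, the functional which equals $1$ on all monomials in the $e_{-\al_i}$ takes on it the value $\prod(-t_a(R)/R-1)^{-1}$. By Proposition \ref{eigen},
\begin{equation}\label{ev}
\textstyle\prod(-t_a(R))\quad\text{is an eigenvalue of}\quad A_RB_R.
\end{equation}

It remains to show that $B_R$ has a limit. Suppose that its leading term is $R^eB'(\la)$, with $e>0$ and $B'\not\equiv0$. Choose a dominant integral $\la$ with all $\la_i\ge l_i$ and $B'(\la)\ne0$. The product of a positive definite matrix and a non-zero real symmetric matrix has a non-zero eigenvalue. So $A_RB_R$ has an unbounded eigenvalue.

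On the other hand, Corollary \ref{large} provides $\dim U$ non-degenerate solutions. By Theorem \ref{known}(ii), the corresponding vectors $\psi$ form a basis. So all eigenvalues of $A_RB_R$ are of the form \eqref{ev}, and they are bounded. This contradiction shows that $B=\lim B_R$ exists. Properties (i) and (ii) pass to the limit.
\end{proof}

\section{Populations at the singular point}\label{at}
In this section we finish the proof of Theorem \ref{core}. In view of Proposition \ref{nocoll}, only the following statement remains to be proved.

\begin{prop}\label{nozero}
Let $\mu$ be transcendental. Then no polynomial of an exact population of type $(\la,\mu)$ vanishes at $0$.
\end{prop}
\begin{proof}
Suppose the contrary. Since the population is exact, there are adjacent elements of $W$ such that one tuple has a root at $0$ and the other has none. After re-indexing, these tuples are $\bs y=\bs y^1$ and $\bs y^{s_i}$. By Lemma \ref{local}, $y_i$ vanishes at $0$ to order $m+1$, where $m=\la_i$. The other components of $\bs y$ do not vanish at $0$.

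Applying an automorphism of the field $\C$, we may assume that $\mu$ is real and dominant. Set $\ga=\deg\bs y$.

\emph{Step 1: a deformation.} Consider tuples $(q_1,\dots,q_r)$ of monic polynomials near $\bs y$, and a small complex parameter $\delta$. Write $q_i=q\hat q$, where $q$ is monic and close to $x^{m+1}$. The function
\[
g=e^{\mu_ix}\,\hat q^{-2}\prod_{j\ne i}q_j^{-a_{ij}}
\]
is holomorphic and nowhere zero in a fixed disc around $0$. Impose the equations of $\mathrm E(\la+\delta\om_i,\mu,\ga)$ at the roots of $\hat q$ and of $q_j$, $j\ne i$. Impose also the $m+1$ equations
\begin{equation}\label{cluster}
xq''-\bigl(m+\delta+xg'/g\bigr)q'\equiv0\pmod q.
\end{equation}
These are $l$ holomorphic equations in $l+1$ unknowns. By Proposition \ref{nocoll} and \eqref{div}, they hold at $\bs y$, $\delta=0$.

By \eqref{cluster}, the non-zero roots of $q$ are simple, and a root at $0$ must have multiplicity $m+1+\delta$. Hence a solution with $\delta=0$ gives a solution either of $\mathrm E(\la,\mu,\ga)$ or of $\mathrm E(s_i\cdot\la,\mu,\ga-(m+1)\al_i)$. By Lemma \ref{finite} there are finitely many of these.

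Consequently there is a sequence of solutions with $\delta\ne0$ converging to $\bs y$, $\delta=0$. Along this sequence $q(0)\ne0$, and the roots of the $q_j$ solve $\mathrm E(\la+\delta\om_i,\mu,\ga)$.

\emph{Step 2: $q(0)=O(\delta)$.} Take the matrices $A=A(\la)$ and $B=B(\la)$ of Proposition \ref{AB}. They are positive semidefinite. So $ABABv=0$ implies $BABv=0$, and this implies $ABv=0$. Thus the resolvent of $AB$ has at most a simple pole at $0$.

It follows that any eigenvalue of $(AB)(\la+\delta\om_i)$ which tends to zero is $O(\delta)$. The number $\prod_jq_j(0)$ is such an eigenvalue. It equals $q(0)$ times a factor with a non-zero limit.

\emph{Step 3: $\delta/q(0)\to0$.} Set $f=x^{m+\delta}g/q^2$. By \eqref{cluster}, $f$ has zero residues at the roots of $q$. Hence in the disc
\[
\int_0^xf\,dx=\frac{x^{m+1+\delta}h(x)}{q(x)},\qquad h\ \text{holomorphic},\qquad h(0)=\frac{g(0)}{(m+1+\delta)\,q(0)}.
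\]
On a fixed circle around the roots of $q$, expand $f=\sum_{k\in\Z}c_kx^{k-1+\delta}$. There is only one primitive of $f$ which is $x^\delta$ times a single-valued function, so on this circle
\[
\frac{x^{m+1}h}{q}=\frac{c_0}{\delta}+\sum_{k\ne0}\frac{c_kx^k}{k+\delta}.
\]
The last sum stays bounded as $\delta\to0$.

By \eqref{QQ}, the limit of $f$ is the derivative of the single-valued function $e^{\mu_ix}y_i^{s_i}/(\mu_iy_i)$. Therefore $c_0\to0$, and $\delta h\to0$ uniformly on the circle. By the maximum principle, $\delta h(0)\to0$. This means that $\delta/q(0)\to0$, contrary to Step 2.
\end{proof}

Theorem \ref{core} is proved. Combining it with Proposition \ref{opers}, we obtain:

\begin{cor}\label{onept}
Let $\mu$ be real and transcendental, and let $\la$ be dominant integral. Then $\mathrm E(\la,\mu,\ga)$ has at least $\dim L_\la[\la-\ga]$ non-degenerate solutions with non-zero coordinates. \qed
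\end{cor}

\section{Applications to the Bethe Ansatz}\label{appl}
In this section we deduce the main theorems from Corollary \ref{onept} and discuss their hypotheses. We fix a real transcendental weight $\mu^0$.

\subsection{Bases of Bethe vectors}
\begin{proof}[Proof of Theorem \ref{main}]
Put $\La_1=R\mu^0$. Choose a decomposition $\ga=\ga_2+\dots+\ga_n$ and divide the variables into groups accordingly. In the $s$-th group substitute
\[
t_a=z_s+(z_s-z_1)\,\tau_a/R,
\]
and multiply the equations by $(z_s-z_1)/R$. As $R\to\infty$, the system tends to the product of the systems $\mathrm E(\La_s,\mu^0,\ga_s)$.

By Corollary \ref{onept} and the implicit function theorem, for large $R$ we obtain
\[
\sum_{\ga_2+\dots+\ga_n=\ga}\ \prod_s\dim L_{\La_s}[\La_s-\ga_s]=d
\]
different non-degenerate solutions. The set of $\La_1$ with at least $d$ non-degenerate solutions is constructible and has an interior point. So it contains a non-empty Zariski open set $\mathcal U$.

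For $\La_1\in\mathcal U$ the $d$ Bethe vectors are orthogonal and have non-zero norms, by Theorem \ref{known}(ii). Taking top components, we see that $\dim\Sing L_{\bs\La}[\La_\infty]\le d$. So these vectors form a basis.

Let $\La_1\in\mathcal U$ be dominant integral, with $\La_\infty$ dominant. All solutions are then isolated, by Lemma \ref{finite}. By Theorem \ref{known}, an additional solution would give a non-zero singular vector orthogonal to our basis, which is impossible. So there are exactly $d$ solutions. Such weights $\La_1$ are Zariski dense, and the condition of having exactly $d$ solutions is constructible. Hence it holds outside a hypersurface.
\end{proof}

\noindent{\bf Remark.} The number of solutions, their non-degeneracy and the number $d$ depend constructibly on all the weights. Let $\mathcal Z\subset(\h^*)^{n-1}$ be a subspace spanned by tuples of dominant integral weights. Then the conclusion of Theorem \ref{main} holds at a generic point of $\h^*\times\mathcal Z$. For $\g=sl_{r+1}$, $n=2$ and $\mathcal Z=\C\om_1$, this is the theorem of \cite[Section 6.5]{MV}.

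\begin{proof}[Proof of Theorem \ref{main2}]
Set $d=\dim L_{\bs\La}[\La_\infty]$. Take $\mu=R\mu^0$ and substitute $t_a=z_s+\tau_a/R$. The argument above gives $d$ non-degenerate solutions for all $\mu$ in a non-empty Zariski open set. Fix such a $\mu$ with $(\mu,\ga')\ne0$ for all $0<\ga'\le\ga$.

Consider the system without shift, but with an extra point $z_0=-R$ of weight $\La_0=R\mu$. It tends to our system as $R\to\infty$, so our $d$ solutions deform to solutions of it. The top components of their Bethe vectors tend to our Bethe vectors. By Lemma \ref{D}(ii),(iii), the Gram matrix of our Bethe vectors is the limit of the Gram matrix of the deformed ones. By Theorem \ref{known}(ii), this limit is diagonal and non-degenerate. So our Bethe vectors form a basis.

An additional solution would be isolated, by Lemma \ref{finite}. For a fixed large $R$ it would give $d+1$ solutions for all $\La_0$ near $R\mu$, contrary to Theorem \ref{main}.
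\end{proof}

\subsection{Counterexamples}\label{counter}
Let $\mu=0$, $n=2$, $z_1=0$ and $z_2=1$. We first show that in every rank $r\geq2$ the exceptional weights in Theorem \ref{main} can be dense in a hypersurface.

\begin{prop}
Choose $i,j$ with $a_{ij}=-1$, and let $\La_2=2\om_i$ and $\ga=2\al_i+\al_j$. Let $\La_1$ be any dominant integral weight with
\[
\langle\La_1,\al_i^\vee\rangle=m,\qquad\langle\La_1,\al_j^\vee\rangle=2q|a_{ji}|,\qquad(q-m)^2=2m(m+1),
\]
where $m$ and $q$ are positive integers. Then $\dim\Sing L_{\bs\La}[\La_\infty]=1$, but system \eqref{BAE} has no solutions.
\end{prop}
\begin{proof}
The weight $\La_2-\ga$ is conjugate under $s_i$ to $\La_2-\al_i-\al_j$, so its weight space in $L_{\La_2}$ is a line. This line is killed by $e_{\al_i}^2$, by $e_{\al_j}^2$ and by the other $e_{\al_k}$. The standard description of tensor product multiplicities gives the first claim.

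After the equation of colour $\al_j$ is divided by $|a_{ji}|$, system \eqref{BAE} becomes the $sl_3$ system of \cite{MV} with $(m_1,m_2,k)=(m,2q,2)$ and $(l_1,l_2)=(2,1)$. By \cite[Section 1.4]{MV}, that system has no solutions if $(2m_1+m_2)^2+k(4m_1-m_2^2)=0$. This condition is equivalent to ours.
\end{proof}

The condition on $m$ and $q$ is the Pell equation $(2m+1)^2-2(q-m)^2=1$. It has infinitely many solutions $(m,q)=(1,3),(8,20),(49,119),\dots$. So these weights $\La_1$ are Zariski dense in a quadric.

Finally, we show that Theorem \ref{main} does not extend to all highest weights $\La_2$.

\begin{prop}
Let $\g$ be of type $B_2$, with short simple root $\al_1$. Let $\La_2=-\om_1$ and $\ga=2\al_1+\al_2$. Then for generic $\La_1$ we have $\dim\Sing L_{\bs\La}[\La_\infty]=2$, but system \eqref{BAE} has at most one solution.
\end{prop}
\begin{proof}
Let $f_1,f_2$ be the Chevalley generators. The space $L_{\La_2}[\La_2-\ga]$ is spanned by $f_1f_2f_1v_{\La_2}$ and $f_2f_1^2v_{\La_2}$. Their Gram matrix $\left(\begin{smallmatrix}1&4\\4&8\end{smallmatrix}\right)$ is non-degenerate. This gives the first claim.

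Let $\La_1=a\om_1+b\om_2$. Rescale the coordinate so that the variable of colour $\al_2$ equals $1$ and $z_2=z$ is unknown. The equation of colour $\al_2$ says that the other two variables are $1+2/(b\pm\xi)$, for some $\xi\ne0$. Set $c=b(b+2)$. The two remaining equations are
\[
z-1=\frac{2\bigl(c\pm(2a+b)\xi\bigr)}{(b\pm\xi)\bigl(c\pm2(a+b+1)\xi+\xi^2\bigr)}.
\]
Eliminating $z$, we get $\bigl((2a+b)(2a+3b+2)-c\bigr)\xi^2=2c^2$. This determines $\xi$ up to sign, and then $z$.
\end{proof}

\end{document}
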